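\documentclass[11pt]{amsart}
\usepackage{amssymb,enumerate,url}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{pro}[thm]{Proposition}
\newtheorem{co}[thm]{Corollary}
\newtheorem*{main}{Main Theorem}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\SO}{\operatorname{SO}}
\newcommand{\SU}{\operatorname{SU}}
\newcommand{\hook}{\mathbin{\lrcorner}}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\grad}{grad}

\begin{document}

\title[Locally conformally closed $G_2$-structures]%
{On the existence of locally conformally closed $\mathbf{G_2}$-structures}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
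  We show that a compact $7$-manifold carries a $G_2$-structure which is
  locally, but not globally, conformal to a closed one if and only if it is
  spin and has positive first Betti number. More precisely, let $\theta$ be
  any closed one-form which is not exact. Then every $G_2$-structure is
  homotopic to one satisfying $d\varphi=\theta\wedge\varphi$, and the twisted
  cohomology class of $\varphi$ can be prescribed. This is the $G_2$
  counterpart of the existence theorem for conformal symplectic structures of
  Eliashberg--Murphy and Bertelson--Meigniez. For $\theta=0$ we obtain, in
  every cohomology class, a smooth closed three-form which is a
  $G_2$-structure away from finitely many copies of $S^1\times S^2$.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

A $G_2$-structure on a $7$-manifold $M$ is given by a positive three-form
$\varphi$, that is, a three-form whose stabiliser at each point is the compact
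group $G_2$. It determines a metric and an orientation. Such forms exist
exactly when $M$ is orientable and spin~\cite{LM}.

Fern\'andez and Gray~\cite{FG} sorted $G_2$-structures into classes by their
torsion, and for each class one wants to know which compact manifolds support
it. For coclosed structures the answer is all spin ones, by an $h$-principle
of Crowley and Nordstr\"om~\cite{CN}. Closed structures, $d\varphi=0$, behave
more like symplectic forms. They exist on all open spin $7$-manifolds by
Gromov's theorem~\cite{Gro,EMi}, but it is not known whether there is one on
$S^7$, see~\cite{FF}. Their metrics are also constrained. Cleyton and
Ivanov~\cite{CI} proved the $G_2$ version of the Goldberg conjecture: on a
compact manifold, a closed $G_2$-structure with Einstein metric is parallel.
This was extended by Bryant~\cite{Br2} and, for complete manifolds, by
Payne~\cite{Pa}.

The conformally invariant form of the closedness condition is
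\begin{equation}\label{lcc}
  d\varphi=\theta\wedge\varphi .
\end{equation}
It defines the Fern\'andez--Gray class $\mathcal W_2\oplus\mathcal W_4$. The
\emph{Lee form} $\theta$ is determined by $\varphi$ and is closed. Where
$\theta=du$, the form $e^{-u}\varphi$ is a closed $G_2$-structure, and so
solutions of~\eqref{lcc} are called \emph{locally conformally closed} (or
locally conformal calibrated). They have been studied by Fern\'andez and
Ugarte~\cite{FU}, by Fino and Raffero~\cite{FR} in connection with the
Einstein condition, and in~\cite{FFR,BR}. The compact examples in these papers
are mapping tori of special $6$-manifolds or quotients of Lie groups. The
subclass $\mathcal W_4$ of locally conformally parallel structures is known
to be very rigid~\cite{IPP}.

In this paper we solve the existence problem for~\eqref{lcc} for every Lee
form which is not exact. Write $d_\theta=d-\theta\wedge{}$, and let
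$H^*_\theta(M)$ be the cohomology of this differential. Manifolds have no
boundary unless we say otherwise.

\begin{main}
  Let $M$ be a compact connected $7$-manifold, let $\theta$ be a closed
  one-form on $M$ which is not exact, and let $a\in H^3_\theta(M)$. Then every
  $G_2$-structure on $M$ is homotopic to a $G_2$-structure $\varphi$ with
  $d\varphi=\theta\wedge\varphi$ and $[\varphi]=a$.
\end{main}

\begin{co}\label{iff}
  A compact connected $7$-manifold admits a $G_2$-structure which is locally,
  but not globally, conformal to a closed one if and only if it is orientable,
  spin and has $b_1>0$.
\end{co}

For instance, $M\#(S^1\times S^6)$ carries such structures for every compact
spin $7$-manifold $M$, and it need not fibre over the circle. The homotopy
invariants of~\cite{CN} are not restricted by~\eqref{lcc}. The class of
$\theta$ may be irrational and as small as we please.

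Applying the Main Theorem to $N\times S^1$, with $a=0$ and $\theta$ a multiple
of the angular form, and passing to the infinite cyclic cover, we get

\begin{co}\label{cob}
  Let $N$ be a compact connected spin $6$-manifold and let $c>0$, $c\neq1$.
  There is an exact $G_2$-structure $\varphi$ on $N\times\R$ whose pull-back
  under the unit translation is $c\varphi$. In particular, $N$ carries an
  exact $\operatorname{SL}(3,\mathbb C)$-form $\rho$ which is joined to $c\rho$
  by a closed $G_2$-cobordism on $N\times[0,1]$, in the sense of
  Donaldson~\cite{Do2}.
\end{co}

Our method does not settle the case where $\theta$ is exact, and so it leaves
the question about $S^7$ open. What it gives in that case is the following.

\begin{thm}\label{near}
  Let $M$ be a compact spin $7$-manifold. Every class in $H^3(M;\R)$ contains
  a smooth closed three-form which is positive outside finitely many disjoint
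  embedded copies of $S^1\times S^2$. In particular, there is an exact form of
  this kind on $S^7$.
\end{thm}

The proofs rest on the hypersurface of \emph{degenerate} three-forms, which
separates the positive forms from those of split type. A degenerate form has a
three-dimensional kernel, and a small perturbation makes it positive provided
the perturbation is positive on that kernel. We start from a closed form which
is allowed to be of split type. It is supplied by convex integration and a
theorem of Mayther~\cite{Ma}. We then insert a large number of small plugs,
built from a flow on a $5$-manifold. They make the form positive except along
two copies of $S^1\times S^2$ in each plug. Finally we connect all of these
$3$-manifolds to a single model tube around a loop on which $\theta$ has
non-zero period, and there they can be opened up. The Main Theorem follows from
a more general result, Theorem~\ref{gen}, which allows $M$ to have boundary.

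Several ideas are borrowed from other settings. Perturbing a degenerate form by
a form which is positive along a foliation goes back to Sullivan~\cite{Su}; compare
also~\cite{ET}. The relation between closed $G_2$-structures and spacelike
submanifolds of $\Lambda^2\R^4$ is due to Baraglia~\cite{Ba} and
Donaldson~\cite{Do1}. Our flow is a variant of Wilson's plug~\cite{Wi}, and the
covering argument is in the spirit of Lohkamp~\cite{Lo}. Placing one special
piece in advance and connecting every defect to it is the strategy
of~\cite{BEM}. The symplectic counterpart of the Main Theorem was proved by
Eliashberg and Murphy~\cite{EMu} and, for all Lee classes, by Bertelson and
Meigniez~\cite{BM}. Those proofs use overtwisted contact structures, which play
no part here.

\section{General properties of degenerate three-forms}

Write $\R^7=\R^3\oplus\R^4$, with coordinates $x=(x_1,x_2,x_3)$ and
$y=(y_0,\dots,y_3)$. Let
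\[
  \omega_1=dy_{01}+dy_{23},\qquad \omega_2=dy_{02}+dy_{31},\qquad
  \omega_3=dy_{03}+dy_{12},
\]
and consider the three-forms
\begin{equation}\label{model}
  \varphi_\lambda=\lambda\,dx_{123}-\sum_i dx_i\wedge\omega_i,
  \qquad \lambda\in\R .
\end{equation}
They are invariant under $\SO(4)$, acting on $\R^3$ as on the self-dual
two-forms. The substitution $(x,y)\mapsto(t^2x,y/t)$ multiplies $\lambda$ by
$t^6$. For a three-form $\varphi$ put
$B_\varphi(u,v)=(u\hook\varphi)\wedge(v\hook\varphi)\wedge\varphi$. Then
\begin{equation}\label{B}
  B_{\varphi_\lambda}=6\bigl(\lambda|dx|^2+|dy|^2\bigr)\otimes
  dx_{123}\wedge dy_{0123}.
\end{equation}
So the forms~\eqref{model} lie in three distinct orbits of $\GL(7,\R)$.

\begin{defn}
  A three-form is \emph{positive}, \emph{degenerate} or \emph{split} if it
  equals $\varphi_\lambda$ in some basis, with $\lambda>0$, $\lambda=0$ or
  $\lambda<0$ respectively. It is \emph{semi-positive} if it is positive or
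  degenerate, and \emph{admissible} if it is of any of the three types.
\end{defn}

The positive and the split orbits are open. Their stabilisers are the compact
and the split form of $G_2$, and the latter has $\SO(4)$ as a maximal compact
subgroup~\cite{Br1}. For a degenerate form the null space $A$ of $B_\varphi$ is
three-dimensional. We call it the \emph{kernel} of $\varphi$.

A $4$-plane $C\subset\R^7$ is \emph{adapted} to a three-form $\varphi$ if
$\varphi|_C=0$ and the map
\[
  \R^7/C\longrightarrow\Lambda^2C^*,\qquad v\longmapsto-(v\hook\varphi)|_C,
\]
is injective, with image on which the wedge product is definite.

\begin{lem}\label{normal}
  If $C$ is adapted to $\varphi$, then there are linear coordinates in which
  $C=\{x=0\}$ and $\varphi=\varphi_\lambda$ for some $\lambda$. They are unique
  up to $\SO(4)$ and the substitutions $(x,y)\mapsto(t^2x,y/t)$.
\end{lem}

\begin{proof}
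  A definite $3$-plane in $\Lambda^2C^*$ is the space of self-dual forms of a
  unique oriented conformal structure on $C$. Choose oriented conformal
  coordinates $y$ on $C$. They determine coordinates $x$ on $\R^7/C$, and after
  extending $y$ to $\R^7$ we have $\varphi=\varphi_{\lambda'}+\nu$, where $\nu$
  is a combination of the $dx_{ij}\wedge dy_k$. Replacing $y$ by
  $y+\sum x_jv_j$, with $v_j\in\R^4$, changes $\nu$ by
  $-\sum_{i,j}dx_{ij}\wedge(v_j\hook\omega_i)$.

  Let $J_i$ be the complex structure corresponding to $\omega_i$ and put
  $u_j=J_jv_j$. If the change vanishes, then $J_iv_j=J_jv_i$, and so
  $u_i+u_j=0$, for all $i\ne j$. Hence all $v_j$ vanish. Both spaces have
  dimension $12$, so exactly one extension of $y$ gives $\nu=0$.
\end{proof}

In particular, $dx_{123}$ orients $\R^7/C$.

\begin{lem}\label{alg}
  \begin{enumerate}[\upshape(i)]
  \item The pairs $(\varphi,C)$ with $C$ adapted to $\varphi$ form a manifold,
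    and $(\varphi,C)\mapsto\varphi$ is a submersion onto the set of admissible
    forms. This set is therefore open.
  \item The fibres over degenerate and over split forms are contractible. The
    kernel of a degenerate form is canonically oriented.
  \item The degenerate forms are a smooth hypersurface. For each compact set of
    degenerate forms there is a constant $K$ such that, for $\varphi$ in this
    set, $\varphi+\mu$ is positive whenever
    \begin{equation}\label{crit}
      |\mu|<K^{-1}\qquad\text{and}\qquad\mu|_A>K|\mu|^2 .
    \end{equation}
    Here $\mu|_A$ is the value of $\mu$ on an oriented orthonormal basis of the
    kernel of $\varphi$.
  \end{enumerate}
\end{lem}

\begin{proof}
  (i) Apart from open conditions, the pairs are defined by the equation
  $\varphi|_C=0$. Its derivative with respect to $C$ alone is the map
  $(\xi_i)\mapsto-\sum\xi_i\wedge\omega_i$ from $(C^*)^3$ to $\Lambda^3C^*$,
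  which is onto.

  (ii) By~\eqref{B}, a plane adapted to $\varphi_0$ is complementary to the
  kernel $A=\{y=0\}$. So the adapted planes are the graphs $x_i=\xi_i(y)$ with
  $\sum\xi_i\wedge\omega_i=0$. They form a vector space, and they all induce the
  same orientation on $A\cong\R^7/C$. By Lemma~\ref{normal}, the fibre over
  $\varphi_{-1}$ is the quotient of split $G_2$ by $\SO(4)$.

  (iii) Near a degenerate form $\varphi$ we can use (i) to choose the bases
  $e_1,\dots,e_7$ of Lemma~\ref{normal} smoothly. Then
  $\lambda(\varphi')=\varphi'(e_1,e_2,e_3)$ is a smooth function whose sign gives
  the type of $\varphi'$. Since $\varphi(u,v,\cdot)=0$ for $u,v\in A$, its
  derivative at $\varphi$ is $\mu\mapsto\mu(e_1,e_2,e_3)$. Taylor's formula
  finishes the proof.
\end{proof}

The set where a semi-positive form on a manifold fails to be positive is its
\emph{degenerate locus}.

\begin{co}\label{pert}
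  Let $\varphi$ be a semi-positive three-form on a compact manifold, and let
  $\mu$ be a three-form with $\mu|_A>0$ on the degenerate locus. Then
  $\varphi+\delta\mu$ is positive for all small $\delta>0$.
\end{co}

\begin{proof}
  Near a point of the degenerate locus, $\lambda(\varphi+\delta\mu)$ is
  non-negative for $\delta=0$ and has positive $\delta$-derivative. The claim
  follows by compactness.
\end{proof}

\begin{rem}\label{recog}
  Suppose that $A$ is a $3$-plane with $\varphi(u,v,\cdot)=0$ for $u,v\in A$,
  and that $u\mapsto-u\hook\varphi$ maps $A$ onto a definite $3$-plane in
  $\Lambda^2(\R^7/A)^*$. Then $\varphi$ is degenerate with kernel $A$. Indeed,
  in suitable coordinates $\varphi-\varphi_0$ is a three-form in the $dy_k$. It
  can be written as $\sum\xi_i\wedge\omega_i$ and absorbed in the $dx_i$.
\end{rem}

\begin{lem}\label{select}
  Let $M$ be a $7$-manifold. In the bundle of admissible forms on $M$, the set
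  of forms which are not positive has a neighbourhood on which an adapted plane
  $C(\varphi)$ can be chosen smoothly. Every admissible form on $M$ is homotopic
  through admissible forms to a positive one. Two positive forms which are
  homotopic through admissible forms, relative to some subset, are homotopic
  through positive forms relative to that subset.
\end{lem}

\begin{proof}
  Over the degenerate forms, and over the split forms, the adapted planes form
  fibre bundles with contractible fibres. Choose a section over the hypersurface
  of degenerate forms. By Lemma~\ref{alg}(i) it extends to a neighbourhood of
  this hypersurface and, after shrinking the neighbourhood, over all split
  forms.

  Let $\nu(\varphi)$ be the pull-back of the positive unit volume form of
  $TM/C(\varphi)$, for some metric on $M$. Choose a function $c\ge0$, supported
  in the domain of $C$, which is large enough for
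  $\varphi+c(\varphi)\nu(\varphi)$ to be always positive. This fibre-preserving
  map is linearly homotopic to the identity through admissible forms. For the
  last statement, choose $c$ to vanish on the images of the two given forms and
  apply the map to the homotopy.
\end{proof}

From now on \emph{homotopic} means homotopic through admissible forms.

\section{Closed admissible three-forms}

Let $\theta$ be a closed one-form on $M$, and let $E$ be the trivial line bundle
with the flat connection $d-\theta$. Then $d_\theta$ is the exterior derivative
on $E$-valued forms. In the rest of the paper forms on $M$ take values in $E$,
we write $d$ for $d_\theta$, and the words closed and exact refer to this
operator. In a local chart we always trivialise $E$ by a positive parallel
section, so that $d$ becomes the usual derivative. This does not affect the type
of a three-form.

A subset of an affine space is \emph{ample} if each of its path components has
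the whole space as convex hull. We need the following algebraic result.

\begin{thm}[Mayther]\label{may}
  For every three-form $\varphi$ and every non-zero one-form $\xi$ on $\R^7$,
  the split forms are an ample subset of $\varphi+\xi\wedge\Lambda^2(\R^7)^*$.
\end{thm}

This is the ampleness condition of~\cite[Theorem 1.4]{Ma}, which is established
for split $G_2$ three-forms in the proof of~\cite[Theorem 1.1]{Ma}.

\begin{pro}\label{convex}
  Let $M$ be a compact $7$-manifold, possibly with boundary. Let $\alpha$ be a
  closed three-form, and let $\varphi$ be an admissible form equal to $\alpha$
  near $\partial M$. Then there is a two-form $\beta$, vanishing near
  $\partial M$, such that $\alpha+d\beta$ is admissible and homotopic to
  $\varphi$ relative to a neighbourhood of $\partial M$.
\end{pro}

\begin{proof}
  Admissibility of $\alpha+d\beta$ is an open condition on the $1$-jet of
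  $\beta$. The form $\varphi-\alpha$ provides a formal solution which is zero
  near the boundary. Gromov's convex integration theorem
  \cite[Chapters 17--18]{EMi} states that an open first-order relation which is
  ample in each principal subspace satisfies the relative $h$-principle. So we
  only have to show that the admissible forms are ample in each affine space
  $\varphi'+\xi\wedge\Lambda^2(\R^7)^*$. By Theorem~\ref{may} it is enough to
  join an admissible $\varphi'$ to a split form by a path of admissible forms in
  this space.

  If $\varphi'$ is positive, we may assume that $\varphi'=\varphi_1$ and that
  $\xi$ is a multiple of $dx_1$, because $G_2$ is transitive on $S^6$. We then
  let $\lambda$ decrease.

  Suppose that $\varphi'=\varphi_0$. If $\xi|_A\neq0$, choose a two-form $b$
  with $(\xi\wedge b)|_A<0$. Then $\varphi_0+t\,\xi\wedge b$ is split for small
  $t>0$. If $\xi|_A=0$, we may take $\xi=dy_0$. For the form
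  $\varphi_0+t\,dy_0\wedge dx_{23}$ we find that
  $B(\partial_{x_1},\partial_{x_1})=0$, while
  $B(\partial_{x_1},\partial_{y_0})$ is $3t$ times the volume form. For small
  $t\neq0$ this form is admissible and $B$ is indefinite, so it is split.
\end{proof}

\section{Degenerate three-forms from flows}

Let $W$ be an oriented $5$-manifold with a nowhere vanishing vector field $V$,
and let $g$ be a metric on the oriented bundle $N=TW/\R V$. The Lie derivative
$\mathcal L_Vg$ is a symmetric form on $N$.

\begin{defn}
  The metric $g$ is \emph{expanding} if the sum of any two eigenvalues of
  $\mathcal L_Vg$ with respect to $g$ is positive.
\end{defn}

Let $Z\subset\Lambda^2T^*W$ be the $S^2$-bundle of self-dual two-forms on $N$ of
length $\sqrt2$. Let $h$ be \emph{minus} the tautological two-form on $Z$. The
preimages of the orbits of $V$ form a three-dimensional foliation $\mathcal F$
of the $7$-manifold $Z$. We orient the leaves by $V$ followed by the fibre.

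\begin{lem}\label{tube}
  If $g$ is expanding, then $dh$ is everywhere degenerate and its oriented
  kernel is $T\mathcal F$.
\end{lem}

\begin{proof}
  In a flow box of $V$ the form $h$ involves only the differentials of the four
  transverse coordinates. Hence $dh(u,v,\cdot)=0$ for $u,v\in T\mathcal F$, and
  $-u\hook dh$ is the derivative of the tautological form along $u$.

  At a given point choose an oriented orthonormal coframe in which
  $\mathcal L_Vg$ is diagonal, with entries $2\mu_0,\dots,2\mu_3$. Let $\omega_i$
  and $\bar\omega_i$ be the associated bases of self-dual and anti-self-dual
  forms. At the point $\omega=\sum n_i\omega_i$ of $Z$, the vertical vectors are
  mapped identically to the self-dual forms orthogonal to $\omega$. Modulo
  these, a lift of $V$ is mapped to
  \[
    m\,\omega+\sum_i m_in_i\bar\omega_i ,\qquad
    m=\tfrac12\sum_k\mu_k ,\quad m_i=\mu_0+\mu_i-m .
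  \]
  The numbers $m\pm m_i$ are the six sums $\mu_k+\mu_l$ with $k<l$, so
  $m>|m_i|$. The image of $T\mathcal F$ is therefore a definite $3$-plane, and
  its projection to the self-dual forms preserves orientation. Now apply
  Remark~\ref{recog}.
\end{proof}

On $\R^7$ put $r=|x|$, and let $\sigma$ be the pull-back of the area form of
$S^2$ under $x/|x|$. The form $r^3\sigma$ is smooth and
$d(r^3\sigma)=3\,dx_{123}$.

The basic example is $W=\{r>0\}\times\R^4$, with
\[
  V=r\partial_r+Y(r,y),\qquad g=r\sum_k(e^k)^2,\qquad e^k=dy_k-Y^k\,dr/r,
\]
where $Y$ is tangent to $\R^4$. We identify $Z$ with $\{x\neq0\}$ by $x=rn$.
Then $h$ becomes
\begin{equation}\label{hY}
  h_Y=-\sum_i x_i\,\omega_i^Y,
\end{equation}
where $\omega_i^Y$ is $\omega_i$ with $e^k$ in place of $dy_k$. Since
$\mathcal L_Ve^k=\sum_l(\partial Y^k/\partial y_l)\,e^l$, the metric is
expanding as soon as the operator norm of $\partial_yY$ satisfies
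\begin{equation}\label{small}
  \|\partial_yY\|<\tfrac12 .
\end{equation}
Where $Y$ vanishes, $h_Y$ extends smoothly over $x=0$ and $dh_Y=\varphi_0$.

Whenever $Z$ is identified with $W\times S^2$ and $f$ is a function on $W$, the
restriction of $d(f\sigma)=df\wedge\sigma$ to the leaves of $\mathcal F$ is a
positive multiple of $Vf$. We shall use this constantly, together with the next
two lemmas. We also use the elementary fact that a smooth non-negative function
$\Lambda$ on an open set satisfies
\begin{equation}\label{glae}
  |d\Lambda|^2\le \text{const}\cdot\Lambda
\end{equation}
on compact subsets, with a constant controlled by the $C^2$-norm.

\begin{lem}\label{flat}
  Let $\lambda\ge0$ be smooth on an open set $D\subset\R^4$, and let
  $\chi\colon D\to[0,1]$ have compact support. Let $\zeta$ be a non-increasing
  function which equals $1$ precisely on $(-\infty,1]$ and vanishes on
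  $[2,\infty)$. For $t\in[0,1]$ put
  $\Lambda=\lambda(y)\bigl(1-t\chi(y)\zeta(r/\eta)\bigr)$. If $\eta>0$ is small,
  then $\varphi_0+d(\Lambda r^3\sigma)$ is semi-positive on
  $\{r\le2\eta\}\times\supp\chi$, and it is degenerate precisely where
  $\Lambda=0$.
\end{lem}

\begin{proof}
  Substitute $\eta x$ for $x$ and divide by $\eta$. The form becomes
  $\varphi_0+\eta^2\mu$, where $\mu=d(\Lambda r^3\sigma)$ is now formed with
  $\eta=1$. We have $\mu|_A=3\Lambda+r\partial_r\Lambda$, where
  $\partial_r\Lambda$ is non-negative and vanishes for $r\le1$. So
  $|\mu|^2\le\text{const}\cdot\mu|_A$ by~\eqref{glae}, and~\eqref{crit} applies.
\end{proof}

We write $B^k(a)$ for the closed ball of radius $a$ in $\R^k$.

\begin{lem}\label{collapse}
  Let $b$ be a two-form on $B^3(3a)\times D$ with $db|_A\ge0$, where
  $A=\R^3\oplus0$. Let $\chi\colon D\to[0,1]$ have compact support. Let $\kappa$
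  be a smooth radial map of the variable $x$ which is zero for $r\le a$, has
  positive Jacobian for $r>a$, and is the identity for $r\ge2a$. Then
  \[
    \hat b=b+\chi\,(\kappa^*b-b)
  \]
  satisfies $d\hat b|_A=(1-\chi)\,db|_A+\chi\,(\kappa^*db)|_A\ge0$. Where
  $r\le a$ and $\chi=1$, it is the pull-back of the restriction of $b$ to
  $\{0\}\times D$.
\end{lem}

\begin{proof}
  The function $\chi$ is constant on each plane $\{y=\text{const}\}$, and
  $\kappa$ preserves these planes.
\end{proof}

\begin{defn}\label{simple}
  A closed semi-positive form is \emph{simple} if its degenerate locus is a
  disjoint union of finitely many embedded copies of $S^1\times S^2$ in the
  interior of the manifold, each with the following properties. It is tangent
  to the kernel, $E$ has trivial holonomy on it, and one of its points is the
  centre of a chart in which the form is
  \begin{equation}\label{chart}
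    \varphi_0+d\bigl(c|y|^2r^3\sigma\bigr),\qquad c>0 .
  \end{equation}
\end{defn}

A positive constant multiple of~\eqref{chart} has the same shape after $x$ is
rescaled. We can now construct the plug.

\begin{pro}\label{plug}
  There are $R>1$ and a function $m\colon\R^4\to[0,1]$, supported in the
  interior of $B^4(R)$ and equal to $1$ on some ball, with the following
  property. Given $\eta\in(0,1]$ and $L\ge0$, put $\Pi=B^3(\eta)\times B^4(R)$.
  Then there are smooth two-forms $\gamma$ and $b$ on $\R^7$ such that:
  \begin{enumerate}[\upshape(i)]
  \item outside a compact subset of the interior of $\Pi$ we have $\gamma=0$
    and $b=\bigl(r^3-Lm(y)\bigr)\sigma$;
  \item $\psi=\varphi_0+d\gamma$ is degenerate everywhere, and is homotopic to
    $\varphi_0$ relative to the complement of $\Pi$;
  \item $\psi+\varepsilon\,db$ is a simple semi-positive form on $\Pi$ for all
    small $\varepsilon>0$.
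  \end{enumerate}
\end{pro}

\begin{proof}
  It is enough to treat $\eta=1$. The general case follows by pulling back under
  $(x,y)\mapsto(x/\eta,y)$ and multiplying $\gamma$ by $\eta$ and $b$ by
  $\eta^3$, since $L$ is arbitrary. Put $s=\log r$ and $W=\R_s\times\R^4$.

  \smallskip\noindent\emph{Step 1: the flow.}
  Embed $S^1\times\R^3$ in $\R^4$, with coordinates $(\vartheta,z)$. By creating
  a cancelling pair of critical points~\cite{Mi}, we obtain a function
  $f(s,z)>0$ which equals $e^{3s}$ outside a compact subset of $\{s<0\}$ and has
  exactly two critical points, non-degenerate and of indices $0$ and $1$. Choose
  a metric on the $(s,z)$-space with two properties. Outside a compact subset of
  $\{s<0\}$ we have $\grad f=\partial_s$. In Morse coordinates $u_k$ at the two
  critical points we have $\grad f=\sum c_ku_k\partial_{u_k}$, with
  \begin{equation}\label{rates}
    (c_k)=(1,1,1,1)\qquad\text{and}\qquad(c_k)=(-1,2,2,2)
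  \end{equation}
  respectively. Let $\beta(s,z)$ have compact support in $\{s<0\}$ and equal $1$
  wherever $\grad f\neq\partial_s$. Put
  \[
    V=\grad f+\beta\,\partial_\vartheta ,
  \]
  and extend $V$ and $f$ to $W$ by $\partial_s$ and $e^{3s}$. Then $Vf>0$ except
  on two closed orbits $\Gamma_0$ and $\Gamma_1$, which lie over the critical
  points of index $0$ and $1$. The field $V$ is joined to $\partial_s$ by a
  compactly supported homotopy of nowhere vanishing fields $V_t$: first deform
  $\grad f$ linearly to $\partial_s$, and then deform $\beta$ to $0$.

  \smallskip\noindent\emph{Step 2: an expanding metric.}
  Choose a metric $g'$ on $N$ which is $\sum(du_k-c_ku_k\,d\vartheta)^2$ near
  $\Gamma_0$ and $\Gamma_1$, and is $r|dy|^2$ outside a compact set
  $Q\subset\{s<0\}$. We take $Q$ to contain the support of $V-\partial_s$.
  By~\eqref{rates}, $g'$ is expanding near the closed orbits. It is also
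  expanding outside $Q$.

  Let $G$ be a non-decreasing function which is constant near $0$ and has
  $G'>0$ on $f(Q)$. Let $\chi_1(s)$ and $\chi_2(y)$ be cut-off functions equal to
  $1$ near $Q$, where $\chi_1$ is non-increasing and supported in $\{s<0\}$ and
  $\chi_2$ has compact support. For a large constant $C$ the function
  $u=\chi_1\chi_2\,(G(f)-C)$ satisfies $Vu\ge0$ on $W$ and $Vu>0$ on
  $Q\setminus(\Gamma_0\cup\Gamma_1)$. Since
  \[
    \mathcal L_V(e^{ku}g')=e^{ku}\bigl(k\,(Vu)\,g'+\mathcal L_Vg'\bigr),
  \]
  the metric $g=e^{ku}g'$ is expanding when $k$ is large. Fix $R>1$ such that
  $\supp\chi_2$ lies in the interior of $B^4(R)$. Then $g=r|dy|^2$ on a
  neighbourhood of $\{s\ge0\}\cup\{|y|\ge R\}$, and $g=a(y)\,r|dy|^2$ for small
  $r$, with $a>0$.

  Join $g$ to $r|dy|^2$ by metrics $g_t$ on $TW/\R V_t$ which have the last two
  properties and are conformal to $|dy|^2$ outside a compact set. This homotopy
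  identifies the associated sphere bundles with $W\times S^2=\{x\neq0\}$, in the
  standard way outside a compact set. Near $x=0$ we have
  $h=-a(y)\sum x_i\omega_i$, so $h$ extends smoothly to $\R^7$. Put
  $\gamma=h+\sum x_i\omega_i$ and $\psi=dh$. By Lemma~\ref{tube} and
  Remark~\ref{recog}, $\psi$ is degenerate everywhere. Its kernel is tangent to
  the foliation $\mathcal F$, which extends over $x=0$ as the foliation
  $\{y=\text{const}\}$.

  For each $t$ and each point $\omega$ of the sphere bundle of $(V_t,g_t)$,
  consider the three-forms $\psi'$ with the following properties. They satisfy
  $\psi'(u,v,\cdot)=0$ for $u,v$ tangent to the leaf. The map
  $u\mapsto-u\hook\psi'$ is the identity on vertical vectors. It sends a lift of
  $V_t$ to a form whose component orthogonal to the vertical vectors lies in the
  half of the positive cone containing $\omega$. These forms are degenerate and
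  make up a non-empty convex set, which contains $dh$ when $g_t$ is expanding. A
  partition of unity therefore gives the homotopy in (ii). For small $r$, where
  $g_t=a_t(y)\,r|dy|^2$, we take it to be $-d(a_t\sum x_i\omega_i)$.

  \smallskip\noindent\emph{Step 3: the form $b$.}
  At most two gradient lines of $f$ converge in forward time to the critical
  point of index $1$. All other lines issuing from the minimum reach $\{s=0\}$.
  So the set of $y$ for which the backward orbit of $(0,y)$ tends to the
  repelling orbit $\Gamma_0$ is open and non-empty. Choose $m$ with compact
  support in this set. Extend it to a function $m_0$ on $W\setminus\Gamma_0$
  which is constant along orbits and vanishes on those that miss
  $\{0\}\times\supp m$. This function is smooth, and it vanishes near $\Gamma_1$
  and for small $r$.

  Let $\zeta$ be zero near $\Gamma_0$, equal to $1$ outside a small neighbourhood
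  of $\Gamma_0$, and a non-decreasing function of $f$ in between. Then
  $\tilde m=1-\zeta(1-m_0)$ is smooth on $W$, constant near each closed orbit,
  and satisfies $V\tilde m\le0$. The form $b=(f-L\tilde m)\sigma$ equals
  $r^3\sigma$ for small $r$ and satisfies (i).

  Let $\Sigma_0,\Sigma_1\cong S^1\times S^2$ be the leaves over the closed
  orbits, and let $\varrho$ be the distance from their union. On $\Pi$ we have,
  with positive constants,
  \begin{equation}\label{quad}
    db|_{T\mathcal F}\ge \text{const}\cdot\varrho^2,\qquad
    |db|\le \text{const}\cdot\varrho .
  \end{equation}
  By~\eqref{crit}, $\psi+\varepsilon\,db$ is semi-positive for small
  $\varepsilon>0$, with degenerate locus $\Sigma_0\cup\Sigma_1$.

  \smallskip\noindent\emph{Step 4: the charts.}
  Pick $p\in\Sigma_i$. Choose coordinates $(x,y)$ centred at $p$ in which the
  leaves are $\{y=\text{const}\}$ and $\psi_p=\varphi_0$. In these coordinates
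  $h$ involves only the $dy_k$. Using a cut-off function of small support,
  replace $h$ near $p$ by its Taylor polynomial of degree one. This is a
  $C^1$-small change which involves only the $dy_k$. So $\psi$ remains degenerate
  with the same kernel, and now $\psi=\varphi_0$ near $p$.

  Near $p$ we have $db=db'$ with $b'=(f-f(p))\sigma=O(|y|^2)$. From here on $r$
  and $\sigma$ refer to the new coordinates. Work in a small box
  $B^3(3a)\times D$ on which $\psi=\varphi_0$, and apply Lemma~\ref{collapse} to
  $b'$, with $\chi=1$ near $y=0$. Near $p$ the result is the pull-back of a
  two-form in $y$. Subtract this pull-back, multiplied by a cut-off function;
  this does not change the derivative along the leaves. We get a form which
  vanishes near $p$. Its derivative along the leaves is non-negative, and is at
  least a constant times $|y|^2$ outside any given neighbourhood of
  $B^3(a)\times\supp\chi$. Now add $c\,\chi'|y|^2r^3\sigma$, where $\chi'$ is
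  supported in the box and equals $1$ near $B^3(a)\times\supp\chi$, and $c>0$ is
  small.

  The total change in $b'$ has compact support in the box and is $O(|y|^2)$. Add
  it to $b$. Then~\eqref{quad} still holds, and $\psi+\varepsilon\,db$ has the
  form~\eqref{chart} near $p$.
\end{proof}

\section{Closed semi-positive forms on a compact manifold}

Outside the plug, the term $-Lm\sigma$ in $b$ looks like the field of a negative
point charge in each plane $\{y=\text{const}\}$. Cutting this field off at a
larger radius increases $\lambda$ there. The charge $L$ can be as large as we
like, and this is the source of the next result.

\begin{thm}\label{semi}
  Let $M$ be a compact $7$-manifold, possibly with boundary. Let $\varphi$ be a
  closed admissible form which is positive near $\partial M$. Then there is a
  two-form $\beta$, vanishing near $\partial M$, such that $\varphi+d\beta$ is a
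  simple semi-positive form, homotopic to $\varphi$ relative to a neighbourhood
  of $\partial M$.
\end{thm}

\begin{proof}
  \emph{Step 1: constants.}
  The choices in this step do not depend on $M$. Let $R$ and $m$ be as in
  Proposition~\ref{plug}. Fix $a\in(0,\frac1{10})$ and $v_*=(x_*,y_*)$ with
  $|x_*|=2$, such that $m=1$ within distance $3a$ of $y_*$. Let $\chi$ be a
  cut-off function on $\R^7$ which equals $1$ on $B^3(1)\times B^4(R+2)$ and is
  supported in $B^7(R+4)$. Let $\zeta(r)$ be non-increasing, with $\zeta=1$ for
  $r\le1$, $\zeta=0$ for $r\ge4$, and $\zeta'<0$ on $[\frac32,\frac52]$. The form
  \[
    \nu=\bigl(\chi r^3-Lm(y)\zeta(r)\bigr)\sigma
  \]
  is smooth away from the disc $\{0\}\times B^4(R)$, is supported in $B^7(R+4)$,
  and involves only the $dx_i$. There are constants $c_0,C_0>0$, independent of
  $L$, such that
  \begin{equation}\label{supply}
    d\nu|_A\ge-C_0\ \text{ off the disc},\qquad
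    d\nu|_A\ge c_0L-C_0\ \text{ where } |v-v_*|\le3a .
  \end{equation}
  Let $n$ bound the number of points in an $(a/2)$-separated subset of
  $B^7(10R+40)$. Put
  \[
    H=nC_0+3,\qquad L=H/c_0,\qquad \eta=a/(100n).
  \]
  Take the plug of Proposition~\ref{plug} for these $L$ and $\eta$, and let
  $\Pi'=B^3(6\eta)\times B^4(R+2)$. We shall choose a small $\varepsilon>0$
  depending only on these data, and afterwards a small scale $\rho>0$.

  \smallskip\noindent\emph{Step 2: frames and charts.}
  Let $S$ be the compact set where $\varphi$ is not positive. By
  Lemma~\ref{select} there is a smooth field of adapted planes on an open
  neighbourhood $U$ of $S$ in the interior of $M$. Let $U'\subset U$ be a compact
  neighbourhood of $S$. By Lemma~\ref{normal}, a volume form on the adapted planes
  determines an $\SO(4)$-structure on $U$, in whose frames
  $\varphi=\varphi_\lambda$ for a function $\lambda$. This function is positive
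  exactly on $U\setminus S$. A change of the volume form multiplies it by an
  arbitrary positive function. So we can arrange that
  \[
    \lambda=\varepsilon\lambda',\qquad -1\le\lambda'\le H,\qquad
    \lambda'=H\ \text{ on }U\setminus U'.
  \]
  Give $U$ the metric for which the frames are orthonormal.

  Let $\{q_j\}$ be a maximal $a\rho$-separated subset of $U'$. Choose a frame
  $e_j\colon\R^7\to T_{q_j}M$ of the $\SO(4)$-structure at each $q_j$, and define
  charts on $B^7(10R+40)$ by
  \[
    \Phi_j(v)=\exp_{q_j}\Bigl(\rho\,e_j\bigl(v-v_*-(\xi_j,0)\bigr)\Bigr),
    \qquad \xi_j\in B^3(a).
  \]
  To read a form in the $j$-th chart, we trivialise $E$ by the parallel section
  equal to $1$ at $q_j$, pull back by $\Phi_j$, and multiply by $\rho^{-3}$. As
  $\rho\to0$ with $\varepsilon$ fixed, the following hold uniformly in $j$. The
  form $\varphi$ reads $\varphi_{\lambda(q_j)}+o(1)$. The transition maps between
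  charts differ by $o(1)$ in the $C^2$-norm from motions in
  $\SO(4)\ltimes\R^7$. The transition constants of $E$ tend to $1$. In
  particular, each set $\Phi_j(B^7(R+4))$ meets at most $n$ of these sets.

  We choose the $\xi_j$ one after another so that the boxes $\Phi_j(\Pi')$ are
  disjoint. At most $n$ earlier boxes are relevant to the $j$-th choice. The
  motions preserve the splitting of $\R^7$, so in the chart with $\xi_j=0$ each
  of these boxes lies in a slab $\{|x-x'|<7\eta\}$. Each therefore excludes at
  most a ball of radius $13\eta$ of values of $\xi_j$, and $n$ such balls do not
  cover $B^3(a)$.

  \smallskip\noindent\emph{Step 3: outside the boxes.}
  Let $\nu_j$ be the two-form which reads $\nu$ in the $j$-th chart and is zero
  elsewhere. Away from the singular discs put
  \[
    \varphi'=\varphi+\varepsilon\sum_j d\nu_j .
  \]
  Work in the $j$-th chart, on $B^7(R+4)$ with the boxes of all other indices
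  removed. There
  \begin{equation}\label{local}
    \varphi'=\varphi_0+\varepsilon\,d(\nu+w_j)+\mathcal E_j,\qquad
    w_j=\tfrac13\lambda'(q_j)\,r^3\sigma+\sum_{k\neq j}T_{kj}^*\nu ,
  \end{equation}
  where the $T_{kj}$ are the approximating motions. The $C^1$-norm of $w_j$ is
  bounded in terms of the data of Step~1. The error $\mathcal E_j$ is smooth and
  closed, and tends to zero uniformly as $\rho\to0$.

  We claim that, for small $\rho$,
  \begin{equation}\label{gain}
    d(\nu+w_j)|_A\ge1\ \text{ outside }\Pi',\qquad
    dw_j|_A\ge1\ \text{ on }\Pi' .
  \end{equation}
  By~\eqref{supply}, the negative contributions add up to no less than
  $-nC_0-1$. If the point under consideration is not in $U'$, then
  $\lambda'(q_j)=H+o(1)$. If it is in $U'$, then it lies within $a\rho$ of some
  $q_k$. In the $k$-th chart it is then within $3a$ of $v_*$, and so it receives
  an additional $c_0L=H$. For a point of $\Pi'$ we have $k\neq j$, because $r<1$
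  there. This proves~\eqref{gain}.

  By~\eqref{crit}, $\varphi'$ is positive at all points of the sets
  $\Phi_j(B^7(R+4))$ which lie outside the boxes, provided first $\varepsilon$
  and then $\rho$ is small. At the remaining points outside the boxes we have
  $\varphi'=\varphi$, which is positive because these points are not in $U'$.

  \smallskip\noindent\emph{Step 4: inside the boxes.}
  On the convex set $\Pi'$ write $\mathcal E_j=d\tau_j$, where $\tau_j\to0$
  uniformly as $\rho\to0$. Apply Lemma~\ref{collapse} to $w_j$, with $2\eta$ in
  place of $a$ and with a cut-off function equal to $1$ on $B^4(R+1)$. As $w_j$
  involves only the $dx_i$, the resulting form $\hat w_j$ vanishes near $\Pi$. It
  agrees with $w_j$ near $\partial\Pi'$ and satisfies $d\hat w_j|_A\ge0$. Let
  $\chi'$ be a fixed function which vanishes near $\Pi$ and equals $1$ near
  $\partial\Pi'$. On $\Pi'$ replace~\eqref{local} by
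  \begin{equation}\label{inside}
    \varphi_0+d\bigl(\gamma+\varepsilon b+\varepsilon\hat w_j+\chi'\tau_j\bigr).
  \end{equation}
  Since $b=\nu$ on $\Pi'\setminus\Pi$, the primitives in~\eqref{local}
  and~\eqref{inside} agree near $\partial\Pi'$. So we obtain a smooth form
  $\varphi+d\beta$ on $M$.

  On $\Pi$ it equals $\psi+\varepsilon\,db$, which is simple. On
  $\Pi'\setminus\Pi$ it equals $\varphi_0+\varepsilon\mu+o(1)$, where
  $\mu|_A\ge3$ and $|\mu|$ is bounded in terms of the data of Step~1. So it is
  positive there.

  Finally, let $\psi_t$ be the homotopy of Proposition~\ref{plug}(ii). Adding
  $\psi_t-\varphi_0$ to $\varphi$ in each box, and then interpolating linearly,
  we join $\varphi$ to $\varphi+d\beta$. In the charts this path stays within
  $O(\varepsilon)+o(1)$ of a fixed compact set of admissible forms. So it consists
  of admissible forms.
\end{proof}

Theorem~\ref{near} follows from Proposition~\ref{convex} and Theorem~\ref{semi},
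with $\theta=0$.

\begin{rem}\label{stuck}
  Each component $\Sigma$ of the degenerate locus constructed above lies in a
  ball, so every closed three-form has zero integral over it.
  Corollary~\ref{pert} therefore cannot be applied with a closed $\mu$. We must
  first change the form so that $\Sigma$ is no longer a compact leaf. This is the
  step at which we need $\theta$ not to be exact.
\end{rem}

\section{Proof of the Main Theorem}

We prove the following more general statement.

\begin{thm}\label{gen}
  Let $M$ be a compact connected $7$-manifold, possibly with boundary, and let
  $\theta$ be a closed one-form which is not exact. Let $\alpha$ be a three-form
  with $d_\theta\alpha=0$, and let $\varphi$ be a $G_2$-structure equal to
  $\alpha$ near $\partial M$. Then there is a two-form $\beta$, vanishing near
  $\partial M$, such that $\alpha+d_\theta\beta$ is a $G_2$-structure. It is
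  homotopic to $\varphi$ through $G_2$-structures, relative to a neighbourhood of
  $\partial M$.
\end{thm}

\begin{proof}
  All changes below are supported in the interior of $M$. By Lemma~\ref{select}
  it is enough to use homotopies through admissible forms. Choose an embedded
  loop in the interior of $M$ on which $\theta$ has period $-\ell<0$.

  \smallskip\noindent\emph{Step 1: the model tube.}
  Write $y=(y_0,z)$ with $z=(y_1,y_2,y_3)$. Let $X$ be the quotient of $\R^7$ by
  the group generated by
  \[
    \tau(x,y_0,z)=(e^\ell x,\;y_0+\ell,\;z).
  \]
  Forms on $\R^7$ which $\tau^*$ multiplies by $e^\ell$ are the forms on $X$ with
  values in the flat line bundle defined by the closed one-form $-dy_0$. Examples
  are $r$, $e^{y_0}$ and $\varphi_0$. From now on let
  \[
    s=\log r-y_0 ,
  \]
  which is invariant under $\tau$. With $s=-\infty$ at $x=0$, put
  \[
    K=\{s\le0,\ |z|\le50\}\ \subset\ T=\{s\le1,\ |z|\le51\}\ \subset X .
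  \]
  Both sets are diffeomorphic to $S^1\times B^3\times B^3$.

  Choose a function $\chi(s)$ with $0\le\chi'\le\frac1{30}$ which vanishes
  precisely for $s\le-40$ and equals $1$ for $s\ge-1$. Let
  \[
    Y=2\chi(s)\,\partial_{y_0},\qquad V=r\partial_r+Y .
  \]
  Then $Vy_0=2\chi$ and $Vs=1-2\chi$. Condition~\eqref{small} holds and
  $\tau^*h_Y=e^\ell h_Y$. So $dh_Y$ is a degenerate form on $X$.

  Let $F(s)$ be a non-decreasing function which equals $e^{3s}$ for $s\le-40$ and
  is constant where $\chi\ge\frac12$. Let $\Theta(t)=e^{-1/t}$ for $t>0$ and
  $\Theta(t)=0$ for $t\le0$. Put
  \[
    f=e^{y_0}\bigl(\Theta(|z|-50)\,F(s)-e^{2s}\,\Theta(s)\bigr).
  \]
  Since $V(y_0+2s)=0$ and $Vs=-1$ for $s\ge0$, we get
  \begin{equation}\label{Vf}
    Vf=e^{y_0}\Bigl(\Theta(|z|-50)\bigl((1-2\chi)F'+2\chi F\bigr)
    +e^{2s}\,\Theta'(s)\Bigr).
  \end{equation}
  The factor $(1-2\chi)F'+2\chi F$ is positive. So $Vf$ vanishes on $K$ and is
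  positive elsewhere. On compact sets away from $x=0$ we have
  $|df|^2\le\text{const}\cdot Vf$, by~\eqref{glae} and because $\Theta(t)=t^2\Theta'(t)$.
  For $s\le-40$ we have
  \begin{equation}\label{lam}
    f=\lambda_T(y)\,r^3,\qquad \lambda_T=e^{-2y_0}\,\Theta(|z|-50),
  \end{equation}
  and there $\mu=d(f\sigma)$ is smooth and satisfies
  $|\mu|^2\le\text{const}\cdot\mu|_A$, again by~\eqref{glae}. By~\eqref{crit} we
  can fix $\varepsilon>0$ such that
  \[
    \varphi_T=d(h_Y+\varepsilon f\sigma)
  \]
  is semi-positive on a neighbourhood of $T$, with degenerate locus $K$.

  \smallskip\noindent\emph{Step 2: a semi-positive form on $M$.}
  Embed a neighbourhood of $T$ along the chosen loop, so that $\varphi_T$ and
  $\varphi$ induce the same orientation. The two flat bundles have the same
  holonomy, and we identify them.

  The positive forms with a given orientation have the homotopy type of
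  $\SO(7)/G_2=\R P^7$, and $T$ retracts onto a circle. So there are two homotopy
  classes of such forms on $T$. They are exchanged when we twist the embedding by
  a non-trivial loop in $\SO(3)$ acting on $z$, because
  $\pi_1\SO(3)\to\pi_1(\SO(7)/G_2)$ is an isomorphism. By Lemma~\ref{select} we
  may therefore assume, after a homotopy, that $\varphi=\varphi_T$ near $T$. The
  holonomy is non-trivial, so $H^*(T;E)=0$. After adding an exact form to
  $\alpha$, we may also assume that $\alpha=\varphi_T$ near $T$.

  Apply Proposition~\ref{convex} and Theorem~\ref{semi} to the complement of a
  small smooth open neighbourhood of $T$. We get a semi-positive form
  $\varphi'=\alpha+d\beta'$ on $M$ which is homotopic to $\varphi$ and equals
  $\varphi_T$ near $T$. Its degenerate locus is
  $K\cup\Sigma_1\cup\dots\cup\Sigma_k$, with $\Sigma_j$ as in
  Definition~\ref{simple}. Let $p_j\in\Sigma_j$ be the centre of the
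  chart~\eqref{chart}.

  \smallskip\noindent\emph{Step 3: corridors.}
  Choose distinct numbers $t_j\in(0,\ell)$, and put
  \[
    I_j=\{(t_j,y_1,0,0): 49\le y_1\le53\},\qquad y^j=(t_j,53,0,0).
  \]
  We shall extend the embedding of $T$ to a neighbourhood in $X$ of
  $T\cup\bigcup_j(\{0\}\times I_j)$, taking $(0,y^j)$ to $p_j$. We shall also
  change $\varphi'$ by a small exact form supported in its positive locus, so that
  near each $\{0\}\times I_j$
  \begin{equation}\label{corr}
    \varphi'=\varphi_0+d\bigl(\lambda(y)\,r^3\sigma\bigr),
  \end{equation}
  where $\lambda\ge0$ vanishes only for $|z|\le50$ and at $y^j$. Near $T$ this
  holds already, with $\lambda=\varepsilon\lambda_T$.

  The complement of $T\cup\bigcup\Sigma_j$ in $M$ is connected. So we can continue
  the images of the segments beyond $T$ to disjoint embedded arcs, parametrised by
  $y_1$, which run in the positive locus and arrive at $p_j$ along the $y_1$-axis
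  of the chart~\eqref{chart}. Continue the trivialisation of $E$ along each arc.
  Rescale $x$ in the chart at $p_j$ accordingly, and translate $y$ by $y^j$.
  Then~\eqref{corr} holds near both ends of the arc.

  In the metric of $\varphi_{3\lambda}$ the vector $\partial_{y_1}$ has length
  $(3\lambda)^{-1/6}$. Define $\lambda>0$ along the middle part of the arc so that
  this is the length of the velocity. The frames in which
  $\varphi'=\varphi_{3\lambda}$ and whose $y_1$-vector is the velocity form a
  principal $\SU(3)$-bundle over this part. Since $\SU(3)$ is connected, there is
  a section which agrees with the coordinate frames near both ends. Extend this
  section to tubular coordinates, and $\lambda$ to a positive function of $y$,
  keeping what is given near the ends.

  The two sides of~\eqref{corr} now differ by a closed form which vanishes along
  the arc and near its ends. The homotopy formula on the normal discs gives a
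  primitive which vanishes near the ends and is of second order in the distance
  from the arc. Cut this primitive off at a small distance from the arc, and
  subtract its derivative. The change is uniformly small and takes place in a
  compact subset of the positive locus. This gives~\eqref{corr}.

  Next choose a cut-off function $\chi_0(y)$ which equals $1$ near the segments
  $I_j$ and is supported in a small neighbourhood of them. Apply
  Lemma~\ref{flat}, with $\eta$ so small that $\{r\le2\eta\}\times\supp\chi_0$
  lies in the region where~\eqref{corr} holds and $s<-40$. We obtain a
  semi-positive form $\varphi''$, homotopic and cohomologous to $\varphi'$. Its
  degenerate locus is
  \[
    K'\cup\bigcup_j\Sigma_j,\qquad K'=K\cup\{r\le\eta,\ \chi_0(y)=1\}.
  \]
  On $K'$ it equals $dh_Y$. Moreover, $K'$ meets $\Sigma_j$ in the ball
  $D_j=\{r\le\eta,\ y=y^j\}$.

  \smallskip\noindent\emph{Step 4: opening the compact leaves.}
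  We now change $Y$ on a compact subset of the interior of $K'\setminus\{x=0\}$.
  The aim is that the backward orbit of the point $(r,y)=(\eta,y^j)$ should leave
  $K'$ through $\{s=0\}$, instead of tending to $r=0$. Put
  $Y'=Y+Y_1+Y_2+Y_3$, where the three fields are defined as follows, in terms of
  a small $\delta>0$.

  Let $\chi_1(y)$ equal $1$ on the $I_j$ and be supported in the interior of
  $\{\chi_0=1,\ |z|>48\}$. Let $\psi_1\colon(0,\eta)\to[0,1]$ have compact support
  and satisfy $\delta\int\psi_1\,dr/r=4$. Near the segments put
  \[
    Y_1=\delta\,\psi_1(r)\chi_1(y)\,\partial_{y_1},
  \]
  and extend it invariantly under $\tau$. Choose $s_1<-41$ such that $Y_1=0$ for
  $s\le s_1+1$, and then $s_2$ with $\delta(s_1-s_2)>\log50$.

  Let $\chi_2(z)$ be a cut-off function equal to $1$ for $|z|\le49$ and supported
  in $\{|z|<50\}$. Let $\psi_2(s)\in[0,1]$ equal $1$ on $[s_2,s_1]$, be supported
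  in $[s_2-1,s_1+1]$, and have $|\psi_2'|\le2$. Put
  \[
    Y_2=\delta\,\psi_2(s)\chi_2(z)\sum_{i=1}^3y_i\partial_{y_i}.
  \]

  Finally let $\chi_3(|z|)$ be non-increasing, with $|\chi_3'|\le\frac1{30}$,
  equal to $1$ for $|z|\le1$ and to $0$ for $|z|\ge48$. Define $Y_3$ by
  \[
    Y+Y_3=2\kappa\,\partial_{y_0},\qquad
    \kappa=1-\bigl(1-\chi(s)\bigr)\bigl(1-\chi(s-s_2)\,\chi_3(|z|)\bigr).
  \]
  The function $\kappa$ takes values in $[0,1]$. It is non-decreasing in $s$ and
  non-increasing in $|z|$.

  We have $\|\partial_yY'\|\le\frac15+O(\delta)$, with a constant independent of
  $\psi_1$, $s_1$ and $s_2$. Fix $\delta$ so that~\eqref{small} holds for $Y'$.
  It then holds for every convex combination of $Y$ and $Y'$. Hence
  \[
    \varphi'''=\varphi''+d(h_{Y'}-h_Y)
  \]
  is semi-positive and homotopic to $\varphi''$, and it has the same degenerate
  locus. On $K'$ its kernel is tangent to the foliation defined by
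  $V'=r\partial_r+Y'$.

  Follow the orbit of $-V'$ which starts at $(\eta,y^j)$. Along it $|z|$ does not
  increase, and $s$ changes at the rate $2\kappa-1$. At first $\kappa=0$. The
  orbit moves along $I_j$ to the end $|z|=49$, by the choice of $\psi_1$, and then
  descends to $s=s_1$. Suppose that $\kappa\le\frac12$ from then on. Then $s$ does
  not increase, and it stays in $[s_2,s_1]$ for a time at least $s_1-s_2$. During
  this time $Y_2$ brings $|z|$ below $1$, where $\kappa=1$. This is a
  contradiction.

  So $\kappa$ becomes larger than $\frac12$. Since $s\le s_1$ up to that moment,
  we then have $|z|<48$, and $Y_1$ plays no further part. From then on $s$
  increases and $\kappa$ does not decrease. The orbit therefore reaches
  $s=\frac12$ in finite time, as required.

  \smallskip\noindent\emph{Step 5: the perturbation.}
  It remains to find an exact three-form which is positive on the kernel of
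  $\varphi'''$ along the degenerate locus.

  Choose a function $F_0(s)$ with $F_0'>0$ which equals $e^s$ for $s\ge s_2-40$
  and is a positive multiple of $e^{3s}$ for $s$ near $-\infty$. Put
  $f_0=e^{y_0}F_0(s)$. Then $V'f_0>0$, because $f_0=r$ where $s\ge s_2-40$, and
  $Y'=0$ elsewhere. Near $x=0$ the function $f_0$ is $r^3$ times a positive
  function of $y$. So $f_0\sigma$ is smooth, and its derivative is positive on the
  kernel at every point of $K'$.

  Consider the arc of the orbit of $-V'$ from $(2\eta,y^j)$ to $\{s=\frac12\}$.
  It is embedded, and both its ends lie outside $K'$. In a thin flow box around it
  choose a section $m_j\ge0$ of $E$ with compact support, which is parallel along
  $V'$ except near the two ends, and is positive at $(\eta,y^j)$. Then $V'm_j=0$
  on $K'$. For a large constant $L$ the section $f_1=f_0-L\sum m_j$ satisfies
  \begin{equation}\label{fone}
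    V'f_1>0\ \text{ on }K'\setminus\{x=0\},\qquad f_1(\eta,y^j)<0\ \text{ for all }j,
  \end{equation}
  and it agrees with $f_0$ near $x=0$.

  Let $\beta_1$ be a two-form on $M$ which equals $f_1\sigma$ near $K'$ and is
  supported in a small neighbourhood of $K'$. Orient $\Sigma_j$ by the kernel, and
  recall that $E$ is trivial on it. Stokes' theorem and~\eqref{fone} give
  \[
    \int_{\Sigma_j\setminus D_j}d\beta_1=-\int_{\partial D_j}f_1\sigma
    =-4\pi f_1(\eta,y^j)>0 .
  \]
  The restriction of $d\beta_1$ to $\Sigma_j$ is positive near $\partial D_j$, and
  $\Sigma_j\setminus D_j$ is connected. So there is a two-form $\beta_2$ with
  compact support in $\Sigma_j\setminus D_j$ such that $d(\beta_1+\beta_2)$ is
  positive on $\Sigma_j\setminus D_j$. Do this for each $j$, and extend $\beta_2$
  to $M$ with support away from $K'$ and $\partial M$.

  The form $\mu=d(\beta_1+\beta_2)$ is positive on the kernel of $\varphi'''$ at
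  every point of the degenerate locus. By Corollary~\ref{pert}, $\varphi'''+t\mu$
  is positive for all small $t>0$. It is homotopic to $\varphi$, and it differs
  from $\alpha$ by the derivative of a two-form supported in the interior of $M$.
\end{proof}

The Main Theorem is the case $\partial M=\emptyset$ of Theorem~\ref{gen}, with
$\alpha$ any representative of $a$. \qed

\smallskip
A solution of~\eqref{lcc} is globally conformal to a closed $G_2$-structure
exactly when its Lee form is exact, so Corollary~\ref{iff} follows. For
Corollary~\ref{cob}, take $M=N\times\R/\Z$, $\theta=-(\log c)\,dt$ and $a=0$, and
multiply the lift of the resulting form to $N\times\R$ by $c^{\,t}$.

\end{document}
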